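\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\uu}{\boldsymbol{u}}
\newcommand{\vv}{\boldsymbol{v}}
\newcommand{\ww}{\boldsymbol{w}}
\newcommand{\ee}{\boldsymbol{e}}
\newcommand{\UU}{\boldsymbol{U}}
\newcommand{\RR}{\boldsymbol{R}}
\newcommand{\gb}{\boldsymbol{g}}
\newcommand{\nn}{\boldsymbol{n}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Vd}{\boldsymbol{V}_h^{\mathrm{div}}}
\newcommand{\Wh}{\boldsymbol{W}_h}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}_h}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jmp}[1]{[\![#1]\!]}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
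\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\title{Convergence of divergence-free interface-capturing FEM\\ for incompressible free-surface Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that interface-capturing methods on fixed, unfitted meshes converge to smooth solutions of the free-surface Euler equations in two and three dimensions. The flow may be rotational and the surface may overturn. The pressure is assumed to be positive and to satisfy the Taylor sign condition. For a level-set method with exactly divergence-free velocities of degree $k$, the errors in the velocity and the fluid domain are of order $h^k$. For a donor-cell volume-of-fluid method they are of order $h^{1/2}$. The air density, the viscosity and the time step each add their square root, and no relation between the parameters is required. The main tool is a relative energy in which the exact pressure measures the interface error.

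\medskip\noindent\emph{Keywords:} water waves, divergence-free FEM, level-set method, volume-of-fluid method, semi-robust error estimates
\end{abstract}

\section{Introduction}

This article deals with the incompressible Euler equations with a free surface,
\begin{equation}\label{eq:euler}
\left\{\begin{aligned}
\partial_t\uu+(\uu\cdot\nabla)\uu+\nabla p=\gb,\quad \nabla\cdot\uu&=0 &&\text{in } D(t),\\
p=0,\quad V_\Gamma&=\uu\cdot\nn &&\text{on } \Gamma(t)=\partial D(t)\cap\Omega,\\
\uu\cdot\nn&=0 &&\text{on } \partial D(t)\cap\partial\Omega,
\end{aligned}\right.
\end{equation}
for $0\le t\le T$ in the container $\Omega=\mathbb{T}^{d-1}\times(0,1)$, $d\in\{2,3\}$. The fluid domain $D(t)\subset\Omega$ is part of the unknown, $\nn$ is its outward normal, $V_\Gamma$ is the normal speed of the free surface and $\gb$ is the constant gravity. There is no surface tension.

Computing free surfaces on a fixed grid goes back to Harlow and Welch \cite{HW65}. Volume-of-fluid and level-set methods \cite{HN81,SSO94,GR11} commonly fill the rest of the container with a light fluid and discretise the one-fluid model
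\begin{equation}\label{eq:onefluid}
\partial_t\phi+\nabla\cdot(\phi\vv)=0,\qquad
\partial_t(\rho\vv)+\nabla\cdot(\rho\vv\otimes\vv-\mu\DD\vv)+\nabla\pi=\rho\gb,\qquad
\nabla\cdot\vv=0 .
\end{equation}
Here $\phi\in[0,1]$ is the volume fraction of water, $\rho=\phi+\delta$ with a small air density $\delta$, $\DD\vv$ is the symmetric gradient and $0\le\mu\le\nu$ is a small viscosity. To our knowledge, it has been open whether any fixed-mesh method of this kind converges to solutions of \eqref{eq:euler}, even without a rate. The limiting density is discontinuous, and the kinetic energy loses control of the air velocity as $\delta\to0$. Moreover, the inviscid two-fluid problem with $\delta>0$ is subject to the Kelvin--Helmholtz instability, so it offers no stable intermediate solution to compare with.

Our first aim is to answer this question for methods of arbitrary order. Let $\chi$ be the indicator function of $D(t)$. For a level-set method with velocities of degree $k\ge d$, mesh size $h$ and time step $\tau$, we prove
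\begin{equation}\label{eq:main}
\norm{\phi_h-\chi}_{L^1}+\norm{\sqrt{\rho_h}\,(\uu_h-\uu)}_{L^2}\le C\big(h^k+\sqrt\tau+\sqrt\delta+\sqrt\nu\,\big)
\end{equation}
at all time levels; $\tau=0$ stands for the semi-discrete method. The constant is independent of $h,\tau,\delta,\nu$ and of how the surface cuts the mesh. Nothing is assumed about the size of the discrete solution or the regularity of the discrete interface.

We start from the analysis of Schroeder and Lube \cite{SL17} for a single fluid in a fixed domain. They compare an exactly divergence-free discrete velocity with an exactly divergence-free approximation of $\uu$. The pressure then drops out, and the Gronwall constant involves Lipschitz norms but no inverse viscosity. With a free surface, one pressure term survives, namely the work of $\nabla p$ on the discrete fluid region. We show that it is cancelled by the time derivative of a nonnegative measure of the interface error.

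The related convergence results known to us fall into three groups.
\begin{itemize}
\item \textbf{One fluid in a fixed domain:} Estimates which remain valid for $\nu=0$ are surveyed in \cite{GJN21}; see also \cite{GSS17} and the recent work \cite{LS26}. The density is constant and there is no interface.
\item \textbf{Variable density on a fixed mesh:} Liu and Walkington \cite{LW07} prove convergence by compactness for discontinuous densities, with fixed positive lower bounds for density and viscosity. The error estimates in \cite{GS11,CLL21} concern viscous flows with smooth positive densities. A conservative method for inviscid flows is constructed in \cite{GG20}.
\item \textbf{Methods which follow the interface:} Boundary integral methods for water waves converge in two \cite{BHL96} and three \cite{HZ02} dimensions, but they require potential flow. Error estimates for a fitted moving-mesh FEM for viscous two-phase flow are given in \cite{LMQ25}.
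\end{itemize}

Our second aim is to treat the basic first-order scheme, in which volume fraction and momentum are transported by donor-cell (upwind) fluxes. We prove \eqref{eq:main} for it with $h^{1/2}$ in place of $h^k$. This is the rate of the upwind scheme for discontinuous data when the velocity is prescribed \cite{MV07}.

Several further ideas are borrowed. The relative energy method is due to Dafermos \cite{Daf79} and DiPerna \cite{DiP79}. Fischer and Hensel \cite{FH20} use a weighted volume error in their weak--strong uniqueness theorem for viscous two-phase flow. Ifrim, Pineau, Tataru and Taylor \cite{IPTT23} use the pressure to measure the distance between two solutions of \eqref{eq:euler}. Transporting a regularised Heaviside function in conservation form is familiar from conservative level-set methods \cite{QKK19}, and enforcing bounds through an entropy variable from \cite{Jue15}. Testing the mass balance with products of velocities is standard; cf.\ \cite{LW07,GG20}.

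\medskip
\textbf{Organisation of the article:} Section \ref{sec:class} describes the exact solution and the high-order methods, whose stability and solvability are shown in Section \ref{sec:stab}. The central part is Section \ref{sec:err}, where \eqref{eq:main} is proved. Section \ref{sec:vof} treats the donor-cell method. Two auxiliary constructions are given in the appendix.

\section{A class of FEM for free-surface flows}\label{sec:class}

We write $(\cdot,\cdot)$ for the $L^2(\Omega)$ product and $\norm{\cdot}_r$ for the $L^r(\Omega)$ norm. Throughout, $h,\tau,\delta\in(0,1]$, $\nu\ge0$ and $t_n=n\tau\le T$. Constants $C$, and those hidden in $\lesssim$, depend only on $T$, $\gb$, the exact solution, the polynomial degree and the shape regularity of the mesh. Whenever $\phi$ is a volume fraction, $\rho$ with the same decorations means $\phi+\delta$.

\subsection{The exact solution}

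\begin{assumption}\label{ass}
The triple $(D,\uu,p)$ solves \eqref{eq:euler} on $[0,T]$, and the following holds.
\begin{enumerate}
\item[(i)] $\Gamma(t)\neq\emptyset$ is a smooth compact embedded hypersurface of $\Omega$ without boundary, depending smoothly on $t$. It separates $D(t)$ from the air region $A(t)=\Omega\setminus\overline{D(t)}$, which is connected.
\item[(ii)] $\uu$ and $p$ are restrictions of $C^\infty$ functions on $[0,T]\times\overline\Omega$.
\item[(iii)] $p>0$ in $\overline{D(t)}\setminus\Gamma(t)$, and $\partial_{\nn}p<0$ on $\Gamma(t)$.
\end{enumerate}
\end{assumption}

\begin{remark}
The inequality $\partial_{\nn}p<0$ is the Taylor sign condition. The problem is locally well-posed under it \cite{Wu99,Lan05,Lin05,CS07} and can be ill-posed without it \cite{Ebi87}. As in \cite{Wu99,Lan05}, (iii) is automatic for an irrotational layer of water which covers the bottom $x_d=0$ and stays away from the lid, with $\gb=-g_0\boldsymbol{e}_d$ and $g_0>0$. Indeed, $-\Delta p=|\nabla\uu|^2\ge0$ and $\partial_{x_d}p=-g_0$ on the bottom, so the strong minimum principle and Hopf's lemma apply. The surface need not be a graph.
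\end{remark}

\begin{lemma}[Extension]\label{lem:ext}
There are smooth extensions $\uu$ of the velocity and $q$ of the pressure to $[0,T]\times\overline\Omega$ such that $\nabla\cdot\uu=0$ in $\Omega$, $\uu\cdot\nn=0$ on $\partial\Omega$, and $q<0$ in $\overline{A(t)}\setminus\Gamma(t)$. The residuals
\[
\RR=\partial_t\uu+(\uu\cdot\nabla)\uu+\nabla q-\gb,\qquad S=\partial_tq+\uu\cdot\nabla q
\]
and the level sets of $q$ satisfy
\begin{equation}\label{eq:ext}
|\RR|\lesssim(1-\chi)|q|,\qquad |S|\lesssim|q|,\qquad \big|\{|q(t)|\le s\}\big|\lesssim s\quad(s>0).
\end{equation}
\end{lemma}

The proof is in the appendix. We fix these extensions. They enter the analysis only, and the methods do not use them.

\subsection{Divergence-free finite element spaces}

Let $\cT$ be a conforming, periodic, shape-regular simplicial mesh of $\Omega$ with maximal diameter $h$. It need not be quasi-uniform. Fix $k\ge d$. On the barycentric refinement of $\cT$, define
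\begin{align*}
\Vd&=\{\vv\text{ continuous, piecewise in }\mathbb{P}_k^d:\ \nabla\cdot\vv=0,\ \vv\cdot\nn=0\text{ on }\partial\Omega\},\\
Z_h&=\{z\text{ continuous, piecewise in }\mathbb{P}_{2k}\}.
\end{align*}
Thus $\Vd$ is the divergence-free subspace of the Scott--Vogelius element; in computations the constraint is imposed by a discrete pressure. We have
\begin{equation}\label{eq:struct}
\vv\cdot\ww\in Z_h,\qquad (\vv,\nabla z)=0\qquad\text{for all }\vv,\ww\in\Vd,\ z\in W^{1,\infty}(\Omega).
\end{equation}
Let $I_h$ be Lagrange interpolation of degree $k$ on $\cT$. In place of the Stokes projection of \cite{SL17} we use a local operator, which is constructed in the appendix.

\begin{lemma}[Divergence-free interpolation]\label{lem:fortin}
There is a linear map $\Pi_h$ from the divergence-free fields in $W^{k+1,\infty}(\Omega)^d$ tangent to $\partial\Omega$ into $\Vd$ such that
\[
\norm{\vv-\Pi_h\vv}_\infty+h\norm{\nabla(\vv-\Pi_h\vv)}_\infty\lesssim h^{k+1}\norm{\vv}_{W^{k+1,\infty}} .
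\]
\end{lemma}

\subsection{Interface-capturing methods}

\begin{definition}[Semi-discrete solution]\label{def:semi}
A semi-discrete solution consists of $\uu_h\in C^1([0,T];\Vd)$ and measurable functions $0\le\phi_h(t)\le1$ such that, for all $z\in Z_h$ and $\vv\in\Vd$, the map $t\mapsto(\phi_h,z)$ is $C^1$ and
\begin{subequations}\label{eq:semi}
\begin{align}
\ddt(\phi_h,z)&=(\phi_h\uu_h,\nabla z),\label{eq:semi-a}\\
\ddt(\rho_h\uu_h,\vv)&=\big(\rho_h\uu_h,(\uu_h\cdot\nabla)\vv\big)-(\mu_h\DD\uu_h,\DD\vv)+(\rho_h\gb,\vv).\label{eq:semi-b}
\end{align}
\end{subequations}
Here $\mu_h=\mu(\phi_h)$ for a smooth function $\mu\colon[0,1]\to[0,\nu]$, which may vanish.
\end{definition}

The representation of $\phi_h$ is left open. For example, $\phi_h$ may be the indicator function of a set which is transported by the flow of $\uu_h$. A method with finitely many unknowns is the \emph{level-set method}
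\begin{equation}\label{eq:ls}
\phi_h=\sigma(\psi_h),\qquad \psi_h\in Z_h,\qquad \sigma(s)=\tfrac12+\tfrac1\pi\arctan s .
\end{equation}
In this case \eqref{eq:semi-a} is the weighted Galerkin equation $\big(\sigma'(\psi_h)(\partial_t\psi_h+\uu_h\cdot\nabla\psi_h),z\big)=0$. There is no stabilisation and no redistancing.

The \emph{fully discrete level-set method} seeks $\psi_h^n\in Z_h$ and $\uu_h^n\in\Vd$ such that, with $\phi_h^n=\sigma(\psi_h^n)$ and for all $z\in Z_h$, $\vv\in\Vd$,
\begin{subequations}\label{eq:full}
\begin{align}
\tau^{-1}(\phi_h^n-\phi_h^{n-1},z)&=(\phi_h^n\uu_h^n,\nabla z),\label{eq:full-a}\\
\tau^{-1}(\rho_h^n\uu_h^n-\rho_h^{n-1}\uu_h^{n-1},\vv)&=\big(\rho_h^n\uu_h^n,(\uu_h^n\cdot\nabla)\vv\big)-(\mu_h^n\DD\uu_h^n,\DD\vv)+(\rho_h^n\gb,\vv).\label{eq:full-b}
\end{align}
\end{subequations}
All integrals are taken exactly.

\section{Stability and solvability}\label{sec:stab}

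We record an elementary inequality. For densities $\rho,\rho^\circ\ge0$, fields $\vv,\vv^\circ,\ww$ and $\ee=\vv-\ww$,
\begin{equation}\label{eq:alg}
\tfrac12(\rho,|\ee|^2)-\tfrac12(\rho^\circ,|\vv^\circ-\ww|^2)\le\big(\rho^\circ(\vv-\vv^\circ),\ee\big)+\tfrac12(\rho-\rho^\circ,|\ee|^2).
\end{equation}
The two sides differ by $\frac12(\rho^\circ,|\vv-\vv^\circ|^2)$.

\begin{lemma}[Relative kinetic energy]\label{lem:kin}
For a semi-discrete solution, $\UU\in C^1([0,T];\Vd)$ and $\ee=\uu_h-\UU$,
\begin{equation}\label{eq:kin-semi}
\ddt\tfrac12(\rho_h,|\ee|^2)\le\big(\rho_h(\gb-\partial_t\UU-(\uu_h\cdot\nabla)\UU),\ee\big)+\tfrac\nu4\norm{\DD\UU}_2^2 .
\end{equation}
For a solution of \eqref{eq:full}, $\ww\in\Vd$ and $\ee=\uu_h^n-\ww$,
\begin{equation}\label{eq:kin-full}
\tfrac12(\rho_h^n,|\ee|^2)-\tfrac12(\rho_h^{n-1},|\uu_h^{n-1}-\ww|^2)\le\tau\big(\rho_h^n(\gb-(\uu_h^n\cdot\nabla)\ww),\ee\big)+\tfrac{\tau\nu}4\norm{\DD\ww}_2^2 .
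\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:struct}, equations \eqref{eq:semi-a} and \eqref{eq:full-a} also hold with $\rho_h$ in place of $\phi_h$. Since $Z_h$ is finite-dimensional,
\[
\ddt(\rho_h,z)=(\rho_h,\partial_tz+\uu_h\cdot\nabla z)\qquad\text{for }z\in C^1([0,T];Z_h).
\]
The choice $z=\uu_h\cdot\vv$ turns \eqref{eq:semi-b} into
\begin{equation}\label{eq:adv}
\big(\rho_h(\partial_t\uu_h+(\uu_h\cdot\nabla)\uu_h),\vv\big)+(\mu_h\DD\uu_h,\DD\vv)=(\rho_h\gb,\vv).
\end{equation}
The choice $z=\frac12|\ee|^2$ shows that the left side of \eqref{eq:kin-semi} equals $(\rho_h(\partial_t\ee+(\uu_h\cdot\nabla)\ee),\ee)$. Now take $\vv=\ee$ in \eqref{eq:adv} and use $-\DD\uu_h:\DD\ee\le\frac14|\DD\UU|^2$.

In the same way, $z=\uu_h^n\cdot\vv$ turns \eqref{eq:full-b} into
\[
\big(\rho_h^{n-1}(\uu_h^n-\uu_h^{n-1}),\vv\big)+\tau\big(\rho_h^n(\uu_h^n\cdot\nabla)\uu_h^n,\vv\big)+\tau(\mu_h^n\DD\uu_h^n,\DD\vv)=\tau(\rho_h^n\gb,\vv),
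\]
and $z=\frac12|\ee|^2$ gives $\frac12(\rho_h^n-\rho_h^{n-1},|\ee|^2)=\tau(\rho_h^n(\uu_h^n\cdot\nabla)\ee,\ee)$. Insert both identities, with $\vv=\ee$, into \eqref{eq:alg}.
\end{proof}

\begin{corollary}[Existence]\label{cor:exist}
For all initial data in $Z_h\times\Vd$, the level-set method \eqref{eq:semi}, \eqref{eq:ls} has a unique solution on $[0,T]$. For every $\tau$, each step of \eqref{eq:full} has a solution.
\end{corollary}

\begin{proof}
Let $\eta(s)=\frac1{2\pi}\log(1+s^2)$, so that $\eta'(s)=s\sigma'(s)$. The sublevel sets of $\psi\mapsto\int_\Omega\eta(\psi)$ in $Z_h$ are bounded. To see this, let $\norm{\psi_j}_\infty\to\infty$. A subsequence of $\psi_j/\norm{\psi_j}_\infty$ converges to a nonzero element of $Z_h$, and Fatou's lemma gives $\int_\Omega\eta(\psi_j)\to\infty$ along it. Furthermore, if $\Sigma'=\sigma$, then \eqref{eq:struct} yields
\begin{equation}\label{eq:casimir}
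(\sigma(\psi)\vv,\nabla\psi)=(\vv,\nabla\Sigma(\psi))=0\qquad\text{for }\psi\in Z_h,\ \vv\in\Vd .
\end{equation}

Equations \eqref{eq:semi-a} and \eqref{eq:adv} form a smooth system of ordinary differential equations with positive definite mass matrices. By \eqref{eq:casimir}, $\int_\Omega\eta(\psi_h)$ is conserved. Estimate \eqref{eq:kin-semi} with $\UU=0$ and $\delta\le\rho_h\le2$ bounds $\uu_h$. Hence the local solution is global.

In \eqref{eq:full}, multiply through by $\tau$ and replace $\tau$ by $\vartheta\tau$ with $\vartheta\in[0,1]$. As $\sigma$ is increasing, $\eta(s)-\eta(r)\le s(\sigma(s)-\sigma(r))$. Testing with $\psi_h^n$ therefore gives $\int_\Omega\eta(\psi_h^n)\le\int_\Omega\eta(\psi_h^{n-1})$. Together with \eqref{eq:kin-full} for $\ww=0$, this bounds all solutions uniformly in $\vartheta$. For $\vartheta=0$ the only solution is $(\psi_h^{n-1},\uu_h^{n-1})$, and the Jacobian there is block triangular with positive definite diagonal blocks. The Brouwer degree is thus one for every $\vartheta$.
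\end{proof}

\section{Error estimates uniform in density ratio and viscosity}\label{sec:err}

A \emph{state} is a pair $(\phi,\vv)$ with $\phi\colon\Omega\to[0,1]$ measurable and $\vv\in L^2(\Omega)^d$. We measure its error at time $t$ by
\begin{equation}\label{eq:D}
\cD(t;\phi,\vv)=\int_\Omega\rho\,|\vv-\uu(t)|^2+\int_\Omega q(t)\,\big(\chi(t)-\phi\big).
\end{equation}
We have $q>0$ where $\chi=1$ and $q\le0$ where $\chi=0$. Since $0\le\phi\le1$, the second integrand equals $|q|\,|\chi-\phi|$. This term is therefore nonnegative, although it is affine in $\phi$. Consequently, a single smooth test function in the mass balance suffices to follow it in time.

\subsection{The pressure as a measure of the interface error}

Let $m(s)=-s\log s-(1-s)\log(1-s)$ be the mixing entropy on $[0,1]$. It will be needed in Section \ref{sec:vof}.

\begin{lemma}[Interface error]\label{lem:L1}
For every state and all $t,t'\in[0,T]$,
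\begin{gather}
\norm{\phi-\chi(t)}_1+\int_\Omega m(\phi)\lesssim\cD(t;\phi,\vv)^{1/2},\label{eq:L1}\\
\cD(t;\phi,\vv)\lesssim\cD(t';\phi,\vv)+|t-t'|.\label{eq:Dt}
\end{gather}
\end{lemma}

\begin{proof}
Put $s=|\phi-\chi|$. Then $m(\phi)=m(s)\le s+s\log(1/s)$. For $y\ge0$ we have $s\log(1/s)\le sy+e^{-y}$ and $s\le sy+e^{1-y}$. Take $y=|q|/\ell$ with $\ell>0$. By \eqref{eq:ext}, $\int_\Omega e^{-|q|/\ell}\lesssim\ell$. Hence the left side of \eqref{eq:L1} is $\lesssim\cD/\ell+\ell$, and we optimise over $\ell$.

The second term in \eqref{eq:D} is $\int_\Omega\max\{q,0\}-(q,\phi)$. Therefore $|\partial_t\cD|\lesssim1+\cD$, which implies \eqref{eq:Dt}.
\end{proof}

A \emph{comparison pair of accuracy} $\omega$, where $0\le\omega\lesssim1$, is a pair $(\UU,Q)$ with norm $\lesssim1$ in $C^1([0,T];W^{1,\infty})$ such that $\nabla\cdot\UU=0$, $\UU\cdot\nn=0$ on $\partial\Omega$, and
\[
\norm{\uu-\UU}_{W^{1,\infty}}+\norm{q-Q}_{W^{1,\infty}}+\norm{\partial_t(\uu-\UU)}_\infty+\norm{\partial_t(q-Q)}_\infty\le\omega\quad\text{on }[0,T].
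\]
The pair $(\uu,q)$ has accuracy $0$. By Lemma \ref{lem:fortin}, the pair $(\Pi_h\uu,I_hq)$ has accuracy $Ch^k$. For a state $(\phi,\vv)$ and $\ee=\vv-\UU(t)$, define
\begin{align*}
\cE(t;\phi,\vv)&=\tfrac12(\rho,|\ee|^2)+(Q,\chi-\phi),\\
\cA(t;\phi,\vv)&=\big(\rho(\gb-(\vv\cdot\nabla)\UU),\ee\big)-(\phi\vv,\nabla Q).
\end{align*}
Below, $\partial_t\cE$ is the derivative with the state held fixed.

\begin{lemma}[Cancellation of the pressure work]\label{lem:key}
For every state and every comparison pair,
\begin{gather}
\tfrac18\cD-C\omega^2\le\cE\le C(\cD+\omega^2),\label{eq:equiv}\\
\partial_t\cE+\cA\le C(\cD+\omega^2+\delta),\label{eq:key}\\
\cE(t_n)-\cE(t_{n-1})+\tau\cA(t_{n-1})\le C\tau\big(\cD(t_n)+\omega^2+\delta+\tau\big).\label{eq:keydisc}
\end{gather}
In \eqref{eq:keydisc}, all terms are evaluated at the same state.
\end{lemma}

\begin{proof}
By \eqref{eq:L1}, $|(Q-q,\chi-\phi)|\lesssim\omega\cD^{1/2}$. The triangle inequality and Young's inequality then give \eqref{eq:equiv}, as well as $(\rho,|\ee|^2)\lesssim\cD+\omega^2$.

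Since $D(t)$ moves with the divergence-free field $\uu$,
\[
\partial_t\cE=-(\rho\,\partial_t\UU,\ee)+(\chi-\phi,\partial_tQ)+(\chi\uu,\nabla Q).
\]
Set $\boldsymbol{a}=\partial_t\UU+(\UU\cdot\nabla)\UU-\gb$. Inserting $\vv=\UU+\ee$ and $\rho=\phi+\delta$, we obtain the identity
\begin{equation}\label{eq:identity}
\begin{aligned}
\partial_t\cE+\cA={}&-\big(\rho(\ee\cdot\nabla)\UU,\ee\big)-\big(\phi(\boldsymbol{a}+\nabla Q),\ee\big)-\delta(\boldsymbol{a},\ee)\\
&+(\chi-\phi,\partial_tQ+\UU\cdot\nabla Q)+\big(\chi(\uu-\UU),\nabla Q\big)=:\mathfrak{T}_1+\dots+\mathfrak{T}_5 .
\end{aligned}
\end{equation}

First, $|\mathfrak{T}_1|\le\norm{\nabla\UU}_\infty(\rho,|\ee|^2)$.

In $\mathfrak{T}_2$ the acceleration is balanced by the pressure gradient, since $\boldsymbol{a}+\nabla Q=\RR+O(\omega)$. By \eqref{eq:ext}, $\phi|\RR|^2\lesssim\phi(1-\chi)|q|\le|q|\,|\chi-\phi|$. Hence
\[
|\mathfrak{T}_2|\lesssim(\phi,|\ee|^2)+(\phi,|\RR|^2)+\omega^2\lesssim\cD+\omega^2 .
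\]

Next, $|\mathfrak{T}_3|\lesssim\delta+\delta\norm{\ee}_2^2\le\delta+(\rho,|\ee|^2)$.

In $\mathfrak{T}_4$ we have $\partial_tQ+\UU\cdot\nabla Q=S+O(\omega)$. By \eqref{eq:ext} and \eqref{eq:L1}, $|\mathfrak{T}_4|\lesssim\cD+\omega\cD^{1/2}$.

Finally, $\chi\nabla q$ is the gradient of the Lipschitz function $\max\{q,0\}$. It is orthogonal to $\uu-\UU$, because this field is divergence-free and tangent to $\partial\Omega$. Therefore
\[
|\mathfrak{T}_5|=\big|\big(\chi(\uu-\UU),\nabla(Q-q)\big)\big|\lesssim\omega^2 .
\]
This proves \eqref{eq:key}.

The left side of \eqref{eq:keydisc} equals
\[
\int_{t_{n-1}}^{t_n}(\partial_t\cE+\cA)(t)\,\mathrm{d}t+\int_{t_{n-1}}^{t_n}\big(\cA(t_{n-1})-\cA(t)\big)\,\mathrm{d}t .
\]
For the first integral, use \eqref{eq:key} and \eqref{eq:Dt}. For the second, note that $|\partial_t\cA|\lesssim(\rho,1+|\vv|^2)\lesssim1+\cD(t_n)$.
\end{proof}

\subsection{Semi-discrete and fully discrete FEM}

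We abbreviate $\cD_h(t)=\cD(t;\phi_h(t),\uu_h(t))$ and $\cD_h^n=\cD(t_n;\phi_h^n,\uu_h^n)$.

\begin{theorem}[Error estimate]\label{thm:main}
Let Assumption \ref{ass} hold.
\begin{enumerate}
\item[(i)] Every semi-discrete solution in the sense of Definition \ref{def:semi} satisfies
\[
\sup_{0\le t\le T}\cD_h(t)\lesssim\cD_h(0)+h^{2k}+\delta+\nu .
\]
\item[(ii)] There is $\tau_0>0$, independent of $h$, $\delta$ and $\nu$, such that for $\tau\le\tau_0$ every solution of \eqref{eq:full} satisfies
\[
\max_n\cD_h^n\lesssim\cD_h^0+h^{2k}+\tau+\delta+\nu .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Take $(\UU,Q)=(\Pi_h\uu,I_hq)$, which has values in $\Vd\times Z_h$ and accuracy $\omega\lesssim h^k$.

(i) Equation \eqref{eq:semi-a} gives
\[
\ddt(Q,\chi-\phi_h)=(\chi-\phi_h,\partial_tQ)+(\chi\uu,\nabla Q)-(\phi_h\uu_h,\nabla Q).
\]
Adding \eqref{eq:kin-semi} and using \eqref{eq:key}, we find
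\[
\ddt\,\cE\big(t;\phi_h(t),\uu_h(t)\big)\le\partial_t\cE+\cA+C\nu\le C\big(\cD_h+h^{2k}+\delta+\nu\big).
\]
Integrate in time, then apply \eqref{eq:equiv} and Gronwall's lemma.

(ii) Use \eqref{eq:kin-full} with $\ww=\UU(t_{n-1})$ and \eqref{eq:full-a} with $z=Q(t_{n-1})$. This gives
\[
\cE(t_{n-1};\phi_h^n,\uu_h^n)-\cE(t_{n-1};\phi_h^{n-1},\uu_h^{n-1})\le\tau\cA(t_{n-1};\phi_h^n,\uu_h^n)+C\tau\nu .
\]
Adding \eqref{eq:keydisc} for the state $(\phi_h^n,\uu_h^n)$ yields
\[
\cE(t_n;\phi_h^n,\uu_h^n)-\cE(t_{n-1};\phi_h^{n-1},\uu_h^{n-1})\le C\tau\big(\cD_h^n+h^{2k}+\tau+\delta+\nu\big).
\]
After summation, \eqref{eq:equiv} shows that
\[
\cD_h^N\le C\big(\cD_h^0+h^{2k}+\tau+\delta+\nu\big)+C\tau\sum_{n=1}^N\cD_h^n .
\]
If $C\tau\le\frac12$, the discrete Gronwall lemma completes the proof.
\end{proof}

\begin{remark}
The proof uses no inverse inequality and no bound on $\uu_h$ in the air other than the weighted energy. Of the exact solution it uses only the properties in Lemma \ref{lem:ext} and the regularity $\uu,q\in C^1([0,T];W^{k+1,\infty})$.
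\end{remark}

It remains to choose initial data which can be computed from $D(0)$ and the initial velocity. Let $\psi_0\in C^\infty(\overline\Omega)$ be positive in $\overline{D(0)}\setminus\Gamma(0)$ and negative in $\overline{A(0)}\setminus\Gamma(0)$, with $\nabla\psi_0\ne0$ on $\Gamma(0)$. Let $\uu_0$ be any smooth divergence-free extension of the initial velocity which is tangent to $\partial\Omega$. From now on, constants may also depend on $\psi_0$ and $\uu_0$.

\begin{corollary}[Convergence rate]\label{cor:rate}
Start the level-set method from $\delta^{-1}I_h\psi_0$ and $\Pi_h\uu_0$. Then \eqref{eq:main} holds on $[0,T]$ for the semi-discrete method, and at all $t_n$ for \eqref{eq:full} with $\tau\le\tau_0$. With $D_h=\{\psi_h>0\}$, the same bound holds for
\[
|D_h\,\triangle\,D|+\norm{\uu_h-\uu}_{L^2(D_h)} .
\]
In particular, the error is $O(h^k)$ if $\tau,\delta,\nu\lesssim h^{2k}$.
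\end{corollary}

\begin{proof}
At $t=0$, both $|\psi_0|$ and $|q|$ are comparable to the distance from $\Gamma(0)$. Where $|\psi_0|>2\norm{\psi_0-I_h\psi_0}_\infty$, the interpolant has the sign of $\psi_0$ and $|\chi-\phi_h|\le2\delta/(\pi|\psi_0|)$. On the remaining set $|q|\lesssim h^{k+1}$, and its measure is $\lesssim h^{k+1}$. Thus $(q,\chi-\phi_h)\lesssim\delta+h^{2k+2}$.

Since $\uu_0=\uu(0)$ in $D(0)$, we have $|\uu_0-\uu(0)|\lesssim(1-\chi)|q|$. Consequently,
\[
(\rho_h,|\Pi_h\uu_0-\uu(0)|^2)\lesssim h^{2k+2}+\delta+(q,\chi-\phi_h).
\]
So the initial error is $\lesssim h^{2k+2}+\delta$. Theorem \ref{thm:main} and \eqref{eq:L1} give \eqref{eq:main}. Finally, $|\phi_h-\chi|\ge\frac12$ on $D_h\triangle D$, and $\rho_h\ge\frac12$ on $D_h$.
\end{proof}

\section{A donor-cell volume-of-fluid method}\label{sec:vof}

Let $P_h$ be the piecewise constant functions on the unrefined mesh $\cT$. Let $\Wh\subset P_h^d$ consist of the fields whose normal component is continuous across interior faces and vanishes on $\partial\Omega$. This is the divergence-free subspace of the lowest-order Raviart--Thomas space. The Raviart--Thomas interpolant $r_h\ww$ of a smooth, divergence-free, tangential field $\ww$ lies in $\Wh$ and satisfies
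\[
\norm{\ww-r_h\ww}_{L^\infty(K)}\lesssim\operatorname{diam}(K)\,\norm{\nabla\ww}_\infty .
\]

For $\vv\in\Wh$ and an interior face $f$, put $F_f=|f|\,|\vv\cdot\nn_f|$. Let $K_-$ be the upwind cell and $K_+$ the downwind cell; the labelling is arbitrary if $F_f=0$. We write $z_\pm$ for the values of $z\in P_h$ and $\jmp{z}=z_+-z_-$. All sums over $f$ run over interior faces. Inflow equals outflow in each cell, so
\begin{equation}\label{eq:telescope}
\sum_fF_f\jmp{z}=0\qquad\text{for all }z\in P_h .
\end{equation}

Given $(\phi^\circ,\vv^\circ)=(\phi_h^{n-1},\uu_h^{n-1})$, the method seeks $(\phi,\vv)=(\phi_h^n,\uu_h^n)\in P_h\times\Wh$ such that
\begin{subequations}\label{eq:vof}
\begin{align}
(\phi-\phi^\circ,z)&=\tau\sum_fF_f\,\phi_-\jmp{z}&&\text{for all }z\in P_h,\label{eq:vof-a}\\
(\rho\vv-\rho^\circ\vv^\circ,\ww)&=\tau\sum_fF_f\,\rho_-\vv_-\cdot\jmp{\ww}+\tau(\rho\gb,\ww)&&\text{for all }\ww\in\Wh .\label{eq:vof-b}
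\end{align}
\end{subequations}
It has no viscosity and involves only cell and face values.

\begin{lemma}[Stability and existence]\label{lem:vof}
Let $0\le\phi^\circ\le1$. Then \eqref{eq:vof} has a solution, and every solution has the following properties.
\begin{enumerate}
\item[(i)] $0\le\phi\le1$.
\item[(ii)] For $\ww\in\Wh$, $\ee=\vv-\ww$ and $G=\sum_fF_f\rho_-|\jmp{\ee}|^2$,
\[
\tfrac12(\rho,|\ee|^2)-\tfrac12(\rho^\circ,|\vv^\circ-\ww|^2)+\tfrac\tau2G\le\tau(\rho\gb,\ee)-\tau\sum_fF_f\,\rho_-\jmp{\ww}\cdot\ee_+ .
\]
\item[(iii)] There are numbers $b_f\ge0$ such that
\[
\tau\sum_fF_fb_f\le\int_\Omega m(\phi)-\int_\Omega m(\phi^\circ),\qquad
|\jmp{\phi}|\le2b_f+\sqrt{2b_f\,\phi_+(1-\phi_+)}\quad\text{if }F_f>0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In a cell $K$, equation \eqref{eq:vof-a} reads
\begin{equation}\label{eq:cell}
|K|(\phi_K-\phi_K^\circ)+\tau\sum_{f:\,K_+=K}F_f(\phi_K-\phi_-)=0 .
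\end{equation}
Evaluating it where $\phi$ is largest and smallest proves (i).

By \eqref{eq:telescope}, equation \eqref{eq:vof-a} also holds for $\rho$. Subtract it, with $z=\vv\cdot\ee$, from \eqref{eq:vof-b} tested with $\ee$. This gives
\[
\big(\rho^\circ(\vv-\vv^\circ),\ee\big)=\tau(\rho\gb,\ee)-\tau\sum_fF_f\rho_-\jmp{\vv}\cdot\ee_+ .
\]
Now use \eqref{eq:alg}, the mass balance with $z=\frac12|\ee|^2$, and $\frac12\jmp{|\ee|^2}-\jmp{\ee}\cdot\ee_+=-\frac12|\jmp{\ee}|^2$. This proves (ii).

For $x\in(0,1)$ and $y\in[0,1]$, let $b(y|x)=m(x)+m'(x)(y-x)-m(y)$. Since $-m''(s)=1/(s(1-s))$ and $s(1-s)\le x(1-x)+|y-x|$ between $x$ and $y$, we have $b\ge0$ and
\[
(y-x)^2\le2b(y|x)\big(x(1-x)+|y-x|\big).
\]
Put $b_f=b(\phi_-|\phi_+)$ if $0<\phi_+<1$, and $b_f=0$ otherwise. If $0<\phi_K<1$, multiplying \eqref{eq:cell} by $m'(\phi_K)$ yields
\[
|K|\big(m(\phi_K)-m(\phi_K^\circ)\big)+\tau\sum_{f:\,K_+=K}F_f\jmp{m(\phi)}\ge\tau\sum_{f:\,K_+=K}F_fb_f .
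\]
If $\phi_K\in\{0,1\}$, all terms in \eqref{eq:cell} have the same sign and hence vanish, so this inequality holds trivially. Summing over $K$ and using \eqref{eq:telescope} gives the first part of (iii). The second part follows because $X^2\le\alpha+\beta X$ with $\alpha,\beta\ge0$ implies $X\le\beta+\sqrt\alpha$.

The equations \eqref{eq:vof} are continuous in $(\phi,\vv)$. Properties (i) and (ii), with $\ww=0$, bound all solutions when $\tau$ is replaced by $\vartheta\tau$, $\vartheta\in[0,1]$. Existence follows by the degree argument of Corollary \ref{cor:exist}.
\end{proof}

\begin{theorem}[Error estimate for the donor-cell method]\label{thm:vof}
Let Assumption \ref{ass} hold and $0\le\phi_h^0\le1$. There is $\tau_0>0$, independent of $h$ and $\delta$, such that for $\tau\le\tau_0$ every solution of \eqref{eq:vof} satisfies
\[
\max_n\cD_h^n\lesssim\cD_h^0+h+\tau+\delta .
\]
If $\phi_h^0$ consists of the cell averages of $\chi(0)$ and $\uu_h^0=r_h\uu_0$, then
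\[
\max_n\Big(\norm{\phi_h^n-\chi(t_n)}_1+\norm{\sqrt{\rho_h^n}\,(\uu_h^n-\uu(t_n))}_2\Big)\lesssim\sqrt h+\sqrt\tau+\sqrt\delta .
\]
\end{theorem}

\begin{proof}
Let $\cE$ and $\cA$ belong to the comparison pair $(\uu,q)$, so that $\omega=0$. Define
\[
\cE_h(t;\phi,\vv)=\tfrac12(\rho,|\vv-r_h\uu|^2)+(q,\chi-\phi).
\]
The interpolation estimate for $\uu$ and $\partial_t\uu$ gives, for every state,
\begin{equation}\label{eq:Eh}
|\cE_h-\cE|+|\partial_t(\cE_h-\cE)|\lesssim h\,(\rho,1+|\vv|)\lesssim h\big(1+\cD^{1/2}\big).
\end{equation}
In particular, $\frac14\cD-Ch\le\cE_h\le C(\cD+h)$.

\emph{Step 1: consistency.} Fix $n$, use the notation of \eqref{eq:vof}, and evaluate $\uu$ and $q$ at $t_{n-1}$. Let $\ww=r_h\uu$ and $\ee=\vv-\ww$, so that $(\rho,|\ee|^2)\lesssim\cD_h^n+h^2+\tau^2$. Denote face means by $\uu_f,q_f$ and cell means of $q$ by $q_\pm$. The divergence theorem in each cell shows that
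\begin{align*}
\big(\rho(\vv\cdot\nabla)\uu,\ee\big)&=\sum_fF_f\big(\rho_-(\uu_f-\ww_-)\cdot\ee_--\rho_+(\uu_f-\ww_+)\cdot\ee_+\big),\\
(\phi\vv,\nabla q)&=\sum_fF_f\big(\phi_-(q_f-q_-)-\phi_+(q_f-q_+)\big).
\end{align*}
Since $\jmp{\rho}=\jmp{\phi}$, it follows that
\begin{align*}
\sum_fF_f\rho_-\jmp{\ww}\cdot\ee_+&=\big(\rho(\vv\cdot\nabla)\uu,\ee\big)+\sum_fF_f\big(\rho_-(\uu_f-\ww_-)\cdot\jmp{\ee}+\jmp{\phi}(\uu_f-\ww_+)\cdot\ee_+\big),\\
\sum_fF_f\phi_-(q_+-q_-)&=(\phi\vv,\nabla q)+\sum_fF_f\jmp{\phi}(q_f-q_+).
\end{align*}
Let $h_f$ be the diameter of $f$. By shape regularity, $|\uu_f-\ww_\pm|+|q_f-q_\pm|\lesssim h_f$ and $|f|h_f\lesssim|K_\pm|$. Combine Lemma \ref{lem:vof}(ii) with \eqref{eq:vof-a}, tested with the cell means of $q$. Replacing $\ee$ by $\vv-\uu$ in the volume terms costs $Ch(\rho,1+|\vv|)$. We obtain
\begin{equation}\label{eq:step1}
\cE_h(t_{n-1};\phi,\vv)-\cE_h(t_{n-1};\phi^\circ,\vv^\circ)+\tfrac\tau2G\le\tau\cA(t_{n-1};\phi,\vv)+C\tau\big(\cD_h^n+h+J\big),
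\end{equation}
where
\[
J=\sum_fF_fh_f\Big(\rho_-|\jmp{\ee}|+|\jmp{\phi}|\,(1+|\ee_+|)\Big).
\]

\emph{Step 2: the face terms.} The normal component of $\vv$ is single-valued. Therefore
\begin{equation}\label{eq:Fbound}
F_f\lesssim|f|\big(1+\min\{|\ee_-|,|\ee_+|\}\big),
\end{equation}
and we may always estimate the flux from the heavier side. Let $*\in\{+,-\}$ denote the side with the larger value of $\phi$, so that $|\jmp{\phi}|\le\phi_*$. Then $|\jmp{\phi}|\,|\ee_+|\le|\jmp{\phi}|\,|\ee_*|+\rho_-|\jmp{\ee}|$. Hence $J\le2J_1+J_2$ with
\[
J_1=\sum_fF_fh_f\rho_-|\jmp{\ee}|,\qquad J_2=\sum_fF_fh_f|\jmp{\phi}|\,(1+|\ee_*|).
\]
For any $\kappa>0$, Young's inequality and \eqref{eq:Fbound} give
\[
J_1\le\kappa G+\frac1{4\kappa}\sum_fF_fh_f^2\rho_-\le\kappa G+\frac{Ch}{\kappa}\,(\rho,1+|\ee|)\le\kappa G+\frac C\kappa\,(h+\cD_h^n).
\]

In $J_2$, a face with $|\ee_*|\ge1$ contributes $\lesssim|K_*|\phi_*|\ee_*|^2$ by \eqref{eq:Fbound}. These contributions sum to $\lesssim(\rho,|\ee|^2)$. On the other faces $F_f\lesssim|f|$. If $F_f>0$, Lemma \ref{lem:vof}(iii) and $h_f\le h\le1$ give
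\[
h_f|\jmp{\phi}|\le3\sqrt h\,b_f+\sqrt h\,h_f\,\phi_+(1-\phi_+).
\]
Since $\phi(1-\phi)\le|\phi-\chi(t_n)|$, estimate \eqref{eq:L1} yields $\sqrt h\int_\Omega\phi(1-\phi)\lesssim h+\cD_h^n$. Altogether,
\[
J_2\lesssim\cD_h^n+h+\tau^2+\sqrt h\sum_fF_fb_f .
\]

\emph{Step 3: summation.} Fix $\kappa$ so small that the multiple of $G$ is absorbed in \eqref{eq:step1}. Add \eqref{eq:keydisc}, and use \eqref{eq:Eh} and \eqref{eq:Dt} to pass from $\cE$ to $\cE_h$. With $\cE_h^n=\cE_h(t_n;\phi_h^n,\uu_h^n)$ and Lemma \ref{lem:vof}(iii), we arrive at
\[
\cE_h^n-\cE_h^{n-1}\le C\tau\big(\cD_h^n+h+\tau+\delta\big)+C\sqrt h\int_\Omega\big(m(\phi_h^n)-m(\phi_h^{n-1})\big).
\]
The last term telescopes. By $m\ge0$ and \eqref{eq:L1}, its sum up to $N$ is at most
\[
C\sqrt h\,(\cD_h^N)^{1/2}\le\tfrac18\cD_h^N+Ch .
\]
Thus $\cD_h^N\le C(\cD_h^0+h+\tau+\delta)+C\tau\sum_{n=1}^N\cD_h^n$, and the discrete Gronwall lemma proves the first claim.

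For the stated initial data, $\phi_h^0=\chi(0)$ outside the cells which meet $\Gamma(0)$. On these cells $|q|\lesssim h$, so $(q,\chi-\phi_h^0)\lesssim h^2$. As in Corollary \ref{cor:rate}, $\cD_h^0\lesssim h^2+\delta$, and \eqref{eq:L1} gives the second claim.
\end{proof}

\begin{remark}
The numerical diffusion is controlled by the production of mixing entropy. The usual weak BV estimate only bounds such a production by a constant, which would lead to the rate $h^{1/4}$. Here \eqref{eq:L1} bounds it by the error itself, which gives $h^{1/2}$.
\end{remark}

\section{Summary and conclusions}

We have shown that one-fluid discretisations on fixed unfitted meshes converge to the free-surface Euler equations for as long as the exact solution is smooth, has positive pressure and satisfies the Taylor sign condition. The mesh size, time step, air density and viscosity may tend to zero independently. The rate is $h^k$ for the level-set method and $h^{1/2}$ for the donor-cell method. The proof rests on exactly divergence-free velocities, as in \cite{SL17}, on the bounds $0\le\phi_h\le1$, and on a mass balance which may be tested with the pressure and with products of velocities.

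The results have limits. Positivity of the pressure in the whole fluid is an additional hypothesis for rotational flows. The interface error is measured by volume, so small spurious droplets are not excluded. The level-set analysis assumes exact integration, and we do not claim that the order $k$ is optimal. Higher order in time, surface tension, trapped air and convergence to a viscous free-surface flow at fixed $\nu>0$ are not treated.

\appendix
\section{Extension and interpolation}

\begin{proof}[Proof of Lemma \ref{lem:ext}]
Each of the two walls is wet for all $t$ or dry for all $t$. Take a smooth extension $\ww$ of the velocity and cut it off near the dry walls, without changing it in the fluid. Then $\ww$ is tangent to $\partial\Omega$. Its flow $\Phi_t$ is a diffeomorphism of $\overline\Omega$ which maps $A(0)$ onto $A(t)$. The function $\nabla\cdot\ww$ vanishes in $D(t)$ and near the dry walls. Hence it vanishes to infinite order on $\partial A(t)$ and has mean zero on $A(t)$. With $j=\det\nabla\Phi_t$, the function $j\,(\nabla\cdot\ww)\circ\Phi_t$ has the same two properties on $A(0)$.

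On the smooth connected domain $A(0)$, Bogovski\u{\i}'s operator is a linear right inverse of the divergence. For every $l\ge0$ it maps the mean-free functions in $H_0^l$ boundedly into $H_0^{l+1}$ \cite[Section III.3]{Gal11}. Apply it to $j\,(\nabla\cdot\ww)\circ\Phi_t$ and extend the result $\hat{\boldsymbol{b}}$ by zero. Then $\hat{\boldsymbol{b}}$ is smooth in space and time. Its Piola transform $\boldsymbol{b}=(j^{-1}\nabla\Phi_t\,\hat{\boldsymbol{b}})\circ\Phi_t^{-1}$ vanishes in $D(t)$ and on $\partial\Omega$, and $\nabla\cdot\boldsymbol{b}=\nabla\cdot\ww$. Set $\uu=\ww-\boldsymbol{b}$.

By the Taylor sign condition, a smooth extension $\tilde p$ of $p$ is negative at the points of $A(t)$ within some fixed distance $r$ of $\Gamma(t)$. Choose a smooth $\zeta$ with values in $[0,1]$ which equals one near $\overline{D(t)}$ and vanishes at distance at least $r$ from it. Set $q=\zeta\tilde p-(1-\zeta)$. By Assumption \ref{ass}(iii) and compactness, $|q|$ is comparable to $\operatorname{dist}(\cdot,\Gamma(t))$. This gives the last bound in \eqref{eq:ext}.

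The residual $\RR$ vanishes in $\overline{D(t)}$. The residual $S$ vanishes on $\Gamma(t)$, since $q=0$ on this surface and the surface moves with $\uu$. Both are Lipschitz continuous, which gives the other two bounds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fortin}]
The construction is the usual one for Fortin operators. As the walls are flat, $I_h\vv$ is tangent to them. For each interior face $f$ of $\cT$, add to $I_h\vv$ a multiple of the normal face bubble, which has degree $d\le k$, so that the flux through $f$ equals that of $\vv$. The coefficient is $\lesssim\norm{\vv-I_h\vv}_{L^\infty(f)}$. The resulting field $\vv_1$ satisfies the local Lagrange interpolation estimates, and $\int_K\nabla\cdot\vv_1=0$ for each $K\in\cT$.

On the barycentric split of a simplex $K$, the divergence maps the continuous piecewise $\mathbb{P}_k$ fields which vanish on $\partial K$ onto the mean-free piecewise $\mathbb{P}_{k-1}$ functions \cite[Theorem 3.1]{GN18}. Fix a linear right inverse on a reference simplex and transfer it by the Piola map. With $h_K=\operatorname{diam}K$, we obtain fields $\ww_K$ vanishing on $\partial K$ such that $\nabla\cdot\ww_K=\nabla\cdot\vv_1$ in $K$ and
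\[
\norm{\ww_K}_{L^\infty(K)}+h_K\norm{\nabla\ww_K}_{L^\infty(K)}\lesssim h_K\norm{\nabla\cdot(\vv_1-\vv)}_{L^\infty(K)}\lesssim h_K^{k+1}\norm{\vv}_{W^{k+1,\infty}} .
\]
Set $\Pi_h\vv=\vv_1-\sum_K\ww_K$.
\end{proof}

\end{document}
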